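\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\U}{{\rm U}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\G}{{\rm G}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}

\begin{document}

\title{\Large\bf Strong convergence of random surface group\\
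representations for the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Haar random matrix representations of a free group converge strongly to its
regular representation. For a closed surface group, the counterpart of the
Haar measure is the Atiyah--Bott--Goldman measure. We prove that the
corresponding random representations converge strongly, with a polynomial bound
on outlying eigenvalues, in the unitary, orthogonal and symplectic cases.
Nonorientable surfaces are included. The proof rests on an inequality for
Wilson loops, obtained by combining partial traces of idempotents with the
Gauss--Bonnet formula. We also deduce that random flat bundles of large rank
over a closed hyperbolic surface have asymptotically optimal spectral gap.
\end{abstract}

\section{Introduction}\label{sec:int}

A unitary representation of a free group $F$ is determined by the images of the
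generators. Choosing them independently from the Haar measure on $\U_N$ gives a
random representation $\rho_N$. By Voiculescu's theorem \cite{v},
\begin{equation}\label{weak}
\frac1N\,\EE\tr\rho_N(\ga)\to\tau(\ga),\qquad N\to\infty,
\end{equation}
where $\tau(1)=1$ and $\tau(\ga)=0$ for $\ga\ne1$. A finer result of Collins and
Male \cite{cm}, which builds on the work of Haagerup and Thorbj{\o}rnsen
\cite{ht}, states that for each element $x$ of the group algebra
\begin{equation}\label{strong}
\|\rho_N(x)\|\to\|x\|
\end{equation}
in probability. The norm on the right is that of the reduced group
$C^*$-algebra. Property \eqref{strong} is called {\it strong convergence}. It
excludes outlying eigenvalues, which \eqref{weak} does not detect; see the
survey \cite{m3}.

Now let $S$ be a closed hyperbolic surface. Its fundamental group $\Ga$ is the
quotient of a free group $F$ of rank $r=2-\chi(S)$ by one relation $R=1$, where
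\[
R=[a_1,b_1]\dots[a_g,b_g]\qquad\text{or}\qquad R=a_1^2\dots a_r^2
\]
in the orientable and nonorientable case, respectively. Let $\G_N$ be one of the
compact groups $\SU_N$, $\SO_N$ or $\Sp_N$, acting in $V=\CC^N$, with $N$ even
in the last case. We identify words with the functions they define on $\G_N^r$.
If $p_t$ is the heat kernel of $\G_N$, consider the probability measures
\begin{equation}\label{measure}
\mu_t=\frac{1}{Z_{N,t}}\,p_t(R)\,dg_1\dots dg_r,\qquad t>0,
\end{equation}
on $\G_N^r$. For orientable $S$ they converge as $t\to0$ to a measure on
$\Hom(\Ga,\G_N)$. Its image in the moduli space is the normalized symplectic
volume of Atiyah--Bott \cite{ab} and Goldman \cite{g}; see Witten \cite{w} and
Sengupta \cite{s}. Only the description \eqref{measure} will be used. From now
on, for any $S$ and all large $N$, we let $\rho_N$ be a random representation of
$\Ga$ whose law is a weak limit point of $\mu_t$ as $t\to0$.

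For orientable $S$ and $\G_N=\SU_N$, Magee obtained an asymptotic expansion of
the {\it Wilson loops} $\EE\tr\rho_N(\ga)$ for each fixed $\ga$ \cite{m1} and
proved \eqref{weak} \cite{m2}. Dahlqvist \cite{d} treated the large $N$ limit of
Wilson loops under the Yang--Mills measure. Strongly convergent unitary
representations of surface groups were constructed by Louder and Magee
\cite{lm}, and Magee, Puder and van Handel \cite{mpv} proved strong convergence
for uniformly random permutation representations. To our knowledge, the question
whether \eqref{strong} holds for the Atiyah--Bott--Goldman measure has remained
open for every series of compact Lie groups.

We answer this question affirmatively for all the classical series. The main
result, Theorem~\ref{thm:main}, gives \eqref{strong} together with the estimate
\begin{equation}\label{mainf}
\PP\big\{\spec\rho_N(x)\not\subset\spec x+(-\ve,\ve)\big\}
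\leqslant\frac{C\,k}{\ve^{33}N}
\end{equation}
for self-adjoint $x\in\Mat_k\ot\CC[\Ga]$ and $0<\ve\leqslant1$.

We use a consequence \eqref{ptrace} of Schur's lemma, a special case of which is
the partial trace relation
\begin{equation}\label{mr}
\tr_m E_T=E_U\,\frac{D(\la)}{D(\mu)}
\end{equation}
for the primitive idempotents of the Brauer algebra, in the form used by Molev
and Rozhkovskaya \cite[Sec.~3]{mr}. Here the tableau $U$ of shape $\mu$ is
obtained from the tableau $T$ of shape $\la$ by removing its last box, and
$D(\la)$ is the dimension of the corresponding representation of the group. In
\cite{mr} this relation is iterated along a tableau to reduce traces to ratios
of dimensions. We apply \eqref{ptrace} to diagrams placed on the regions cut out by a curve
in $S$. Each crossing of the curve then admits two bounds in terms of
dimensions. Interpolating between them according to the angle of the crossing,
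and using the Gauss--Bonnet formula, we get
\begin{equation}\label{keyintro}
\Big|D(\la)\int\chi_\la(R)\,\tr w\Big|\leqslant
N^{\kappa/2\pi}\sum\prod_f D(\la_f)^{-|f|/2\pi}.
\end{equation}
The curve represents the word $w$ and has total turning $\kappa$, the region $f$
has area $|f|$, and the sum runs over labelings of the regions; see
Proposition~\ref{prop:key}. Applied to a curve close to a geodesic,
\eqref{keyintro} gives a short proof of \eqref{weak}, which appears to be new in
the orthogonal, symplectic and nonorientable cases. Applied to an arbitrary
word, it gives a truncation of the character expansion which is uniform in the
length of the word.

The expansion of a Wilson loop as a sum over labelings goes back to Witten
\cite{w}; such formulas also appear in \cite[Appendix~B]{d}. To pass from traces
to norms we use the polynomial method of Chen, Garza-Vargas, Tropp and van
Handel \cite{cgtv}, with approximate rationality in place of exact rationality
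as in \cite{mpv}. The first order correction is removed by the duality
$N\mapsto-N$, an argument taken from \cite{cgv}.

The exponent $33$ in \eqref{mainf} is a by-product of the proof, and we have not
tried to optimize it. We do not consider the compositions of $\rho_N$ with
higher representations of $\G_N$.

\section{Idempotents and dimensions}\label{sec:idem}

We write $L(\la)$ for the irreducible representation of $\G_N$ with highest
weight $\la$, and $\chi_\la$ and $D(\la)$ for its character and dimension.
Highest weights will be called {\it labels}. Set $n=\lfloor N/2\rfloor$. For
$\SO_N$ and $\Sp_N$ a label is an $n$-tuple of integers, and its {\it size} is
$|\la|=\sum|\la_i|$. For $\SU_N$ it is an $N$-tuple of integers modulo a common
shift, and $|\la|$ is the minimum of $\sum|\la_i|$ over all representatives.
Dual representations have labels of the same size.

All weights of $V$ have multiplicity one. Hence $L(\mu)\ot V$ is multiplicity
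free and has at most $N$ summands $L(\la)$, with $\la-\mu$ a weight of $V$. The
same holds for $V^*$. We call $\la$ and $\mu$ {\it neighbors} if $L(\la)$ or its
dual occurs in $L(\mu)\ot V$ or $L(\mu)\ot V^*$. This relation is symmetric, each
label has at most $4N$ neighbors, and neighbors satisfy
\begin{equation}\label{neigh}
\big||\la|-|\mu|\big|\leqslant1,\qquad
N^{-1}\leqslant D(\la)/D(\mu)\leqslant N.
\end{equation}

Let $E$ be the orthogonal projection of $L(\mu)\ot V$ onto a summand $L(\la)$.
Its partial trace over $V$ is the scalar operator
\begin{equation}\label{ptrace}
\tr_V E=\frac{D(\la)}{D(\mu)}.
\end{equation}
When $\la$ is obtained from a Young diagram $\mu$ by adding a box, this is
\eqref{mr}. For arbitrary labels it follows from Schur's lemma by comparing
traces.

Take an invariant unit vector $\xi\in L(\la)^*\ot L(\mu)\ot V$. Regarded as a map
$L(\la)\to L(\mu)\ot V$, it satisfies $\xi\xi^*=E/D(\la)$. By \eqref{ptrace} we
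then have $\tr_V\xi\xi^*=1/D(\mu)$. Therefore the operator norms of the two maps
defined by $\xi$ are
\begin{equation}\label{norms}
\|\xi\|_{L(\la)\to L(\mu)\ot V}=D(\la)^{-1/2},\qquad
\|\xi\|_{L(\mu)^*\to L(\la)^*\ot V}=D(\mu)^{-1/2}.
\end{equation}
The transposed maps have the same norms, and $V$ may be replaced by $V^*$.

Now let $L_1,\dots,L_4$ be irreducible representations of dimensions
$D_1,\dots,D_4$, with indices read modulo $4$. Suppose that
$V_1,V_2\in\{V,V^*\}$ and $V_3=V_1^*$, $V_4=V_2^*$. Given invariant unit vectors
$\xi_i\in L_i^*\ot L_{i+1}\ot V_i$, let $W$ be the number obtained from
$\xi_1\ot\dots\ot\xi_4$ by contracting each $L_i$ with $L_i^*$ and each $V_i$
with $V_{i+2}$.

\begin{lem}\label{lem:cross}
For any $0\leqslant\theta\leqslant\pi$ we have
\[
|W|\leqslant (D_1D_3)^{-(\pi-\theta)/2\pi}\,(D_2D_4)^{-\theta/2\pi}.
\]
\end{lem}

\begin{proof}
The number $W$ is the trace of the composition
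\[
L_1\xrightarrow{\ \xi_1\ }L_2\ot V_1\xrightarrow{\ \xi_2\ }L_3\ot V_2\ot V_1
\cong L_3\ot V_1\ot V_2\xrightarrow{\ \xi_3\ }L_4\ot V_2
\xrightarrow{\ \xi_4\ }L_1.
\]
By \eqref{norms}, the four arrows have norms $D_1^{-1/2}$, $D_2^{-1/2}$,
$D_4^{-1/2}$ and $D_1^{-1/2}$. Hence $|W|\leqslant(D_2D_4)^{-1/2}$. A cyclic
shift of indices gives $|W|\leqslant(D_1D_3)^{-1/2}$. The claim is a weighted
geometric mean of these two bounds.
\end{proof}

We will also need a tail estimate for the Witten zeta function. The second half
of its proof follows an argument of Guralnick, Larsen and Manack \cite{glm}.

\begin{lem}\label{lem:tail}
There is an absolute constant $C$ such that for $K\geqslant1$ and
$N\geqslant CK^2$,
\[
\sum_{|\la|\geqslant K}D(\la)^{-1}\leqslant C\,N^{-K/4}.
\]
\end{lem}

\begin{proof}
It suffices to show that $D(\la)\geqslant N^{K/2}$ for $|\la|\geqslant K$, and
that $\sum_\la D(\la)^{-1/2}$ is bounded for large $N$.

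By a {\it column} we mean one of the labels $(1^s,0,\dots,0)$ with
$s\leqslant n$, the label $(1^{n-1},-1)$ for $\SO_{2n}$, or a label
$(0,\dots,0,(-1)^s)$ for $\SU_N$, with $s<N/2$ entries equal to $-1$. Every label
is a sum of columns whose sizes add up to $|\la|$. By the Weyl dimension formula,
deleting columns does not increase the dimension.

If $\la$ contains a column of size $s\geqslant K$, then the Weyl group orbit of
this column has at least $\binom Ns$ elements for $\SU_N$, and at least
$2^{s-1}\binom ns$ elements for the other groups. Otherwise some of the columns
add up to a label $\mu$ of size $s$ with $K\leqslant s<2K$. A dominant weight with
exactly $s$ nonzero coordinates, each equal to $\pm1$, lies below $\mu$ in the
dominance order. So it is a weight of $L(\mu)$, and its orbit has at least
$\binom ns$ elements. In all cases
\[
D(\la)\geqslant\min\Big\{\binom nK,\ 2^{n-K}\Big\}\geqslant N^{K/2},
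\]
provided that $C$ is large enough.

For the second claim let $l$ be the rank of $\G_N$, and let $m_1,\dots,m_l$ be
the coordinates of $\la$ in the basis of fundamental weights. The sum of the
simple coroots along a path $\pi$ in the Dynkin diagram is a coroot. Its factor
in the Weyl formula is the arithmetic mean of the numbers $1+m_i$ over the nodes
of $\pi$, and all remaining factors are at least $1$. Passing to geometric means,
we get
\[
D(\la)\geqslant\prod_{i=1}^l(1+m_i)^{v_i},\qquad
v_i=\sum_{\pi\ni i}\frac1{|\pi|},
\]
where $|\pi|$ is the number of nodes. The diagram is covered by two paths with
$l-1$ nodes each. For a node $i$, choose one of them containing $i$, and let
$k_i\leqslant l/2$ be the position of $i$ counted from the nearer end. For
$j\leqslant l/2$ the node lies in at least $\min\{j,k_i\}$ paths with $j$ nodes.
Hence $v_i\geqslant\max\{k_i,\log(l/2)\}$. Each value of $k_i$ occurs at most four
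times. Once $\log(l/2)\geqslant4$, we obtain
\[
\sum_\la D(\la)^{-1/2}\leqslant\prod_{i=1}^l\sum_{m\geqslant0}(1+m)^{-v_i/2}
\leqslant\prod_{k\geqslant1}\big(1+3\cdot2^{-k/2}\big)^4<\infty.\qedhere
\]
\end{proof}

\section{Wilson loops for classical groups}\label{sec:wl}

For a word $w\in F$ and a label $\la$ set
\[
I_\la(w)=\int_{\G_N^r}\chi_\la(R)\,\tr w\ dg_1\dots dg_r.
\]
In this section $C$ denotes constants which depend only on $S$.

\subsection{Sums over labelings}\label{subsec:lab}

Fix a point $p\in S$ and identify $F$ with $\pi_1(S\setminus\{p\})$ so that $R$
is a loop around $p$. A {\it polygon} is a closed piecewise geodesic curve $c$ in
$S\setminus\{p\}$ whose only multiple points are transverse double points in the
interiors of its segments. These points are the {\it crossings} of $c$. Let
$\kappa(c)$ be the sum of the absolute values of the turning angles at the break
points. The components of $S\setminus c$ are the {\it regions} of $c$, and $|f|$
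denotes the area of a region $f$.

\begin{prop}\label{prop:key}
If a polygon $c$ represents the conjugacy class of $w\in F$, then
\begin{equation}\label{key}
\big|D(\la)\,I_\la(w)\big|\leqslant N^{\kappa(c)/2\pi}\,
\sum\,\prod_f D(\la_f)^{-|f|/2\pi}.
\end{equation}
The sum is taken over the assignments $f\mapsto\la_f$ of labels to the regions
such that the region containing $p$ has label $\la$, and the labels on the two
sides of each arc of $c$ are neighbors.
\end{prop}

\begin{proof}
Triangulate $S$ so that $c$ is a subcomplex and $p$ lies inside a triangle
$\si_0$. Orient the edges and triangles, taking for $\si_0$ the orientation of
$R$. Attach independent Haar elements $A_e\in\G_N$ to the edges, and write $A_c$
and $A_{\partial\si}$ for their products along $c$ and along the boundary of a
triangle $\si$. Consider the sum
\begin{equation}\label{lattice}
\sum\ \int\tr A_c\,\prod_\si D(\la_\si)\,\chi_{\la_\si}(A_{\partial\si})\,
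\prod_e dA_e
\end{equation}
over all labelings of the triangles with $\la_{\si_0}=\la$. We will evaluate it
in two ways.

First integrate over all edges for a fixed labeling. The element $A_e$ acts in
the tensor product of the representations attached to the two triangles at $e$,
with a third factor $V$ if $e$ lies on $c$. Some factors are dualized according
to the orientations. The integral over $A_e$ is the orthogonal projection onto
the invariants of this product, and their dimension is at most one.

For a nonzero term, the labels across an edge off $c$ must be equal or dual, as
prescribed by the orientations, and the labels across an edge of $c$ must be
neighbors. Such a labeling is determined by the labels $\la_f$ of one chosen
triangle in each region $f$, where we choose $\si_0$ in its region. In
particular, only finitely many terms of \eqref{lattice} are nonzero. Write
$D_f=D(\la_f)$.

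Each projection has the form $\xi_e\xi_e^*$ with an invariant unit vector
$\xi_e$. Attach $\xi_e$ to one end of $e$ and $\xi_e^*$ to the other. The
integral then becomes a product of contractions at the vertices. If $e$ is
interior to a region $f$, then $\xi_e$ is $D_f^{-1/2}$ times a unitary
intertwiner. We extract the factor $D_f^{-1}$ for this edge and keep the
unitaries at its ends. There are three kinds of vertices. A vertex interior to
$f$ gives the trace of a unitary operator, of modulus at most $D_f$. A vertex of
$c$ other than a crossing gives the inner product of two unit vectors. A crossing
$v$ gives a number $W_v$ of the form considered in Lemma~\ref{lem:cross}.

Each triangle of $f$ also carries the factor $D_f$. The alternating count of the
open cells of $f$ is its Euler characteristic. So the modulus of the term is at
most
\begin{equation}\label{term}
\prod_f D_f^{\chi(f)}\,\prod_v|W_v|.
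\end{equation}
The four corners at a crossing have angles $\theta,\pi-\theta,\theta,\pi-\theta$.
Apply Lemma~\ref{lem:cross} with this value of $\theta$. Then each corner at a
crossing, of angle $\vartheta$ and lying in a region $f$, contributes
$D_f^{-(\pi-\vartheta)/2\pi}$ to the bound. On the other hand, the Gauss--Bonnet
formula reads
\[
2\pi\chi(f)=-|f|+\sum(\pi-\vartheta),
\]
summed over the corners of $f$ both at crossings and at break points. A break
point with turning angle $\varphi$ has a corner of angle $\pi-\varphi$ in some
region $f$ and a corner of angle $\pi+\varphi$ in some region $f'$. Hence
\eqref{term} is at most
\[
\prod_f D_f^{-|f|/2\pi}\prod_{\text{break points}}
\Big(\frac{D_f}{D_{f'}}\Big)^{\varphi/2\pi}
\leqslant N^{\kappa(c)/2\pi}\prod_f D_f^{-|f|/2\pi},
\]
where we used \eqref{neigh}. Thus the modulus of \eqref{lattice} is bounded by
the right hand side of \eqref{key}.

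For the second evaluation choose a spanning tree of the dual graph, rooted at
$\si_0$. For any linear combination $\Phi$ of matrix elements of $\G_N$ we have
\[
\sum_\mu D(\mu)\int\chi_\mu(gh^{-1})\,\Phi(g)\,dg=\Phi(h).
\]
Take a leaf of the tree and let $e$ be the edge separating it from its parent.
Summing over the label of the leaf and integrating over $A_e$ replaces $A_e$ by
the product along the rest of the boundary of the leaf. This merges the leaf with
its parent and pushes $c$ across it.

After all cells have been merged with $\si_0$, the remaining edges form a
deformation retract of $S\setminus\{p\}$. Independent Haar elements on them give
independent Haar elements on any free basis of $F$, since Nielsen transformations
preserve the Haar measure. The curve represents $w$, and the boundary of the
single remaining cell represents $R$. So \eqref{lattice} equals
$D(\la)I_\la(w)$.
\end{proof}

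\begin{cor}\label{cor:crude}
If $w$ has length at most $L$, where $L\geqslant1$, then for all labels $\la$
\[
\big|D(\la)\,I_\la(w)\big|\leqslant N^{CL^2}D(\la)^{-1}.
\]
\end{cor}

\begin{proof}
Represent the generators of $F$ by fixed piecewise geodesic loops, whose segments
are shorter than half the injectivity radius. Concatenate them according to $w$
and move the break points slightly into general position. For $w=1$ take a small
triangle. We get a polygon $c$ with at most $CL$ segments, any two of which cross
at most once. So $\kappa(c)\leqslant CL$, and by Euler's formula the number $m$
of regions is at most $CL^2$.

The sum in \eqref{key} has at most $(4N)^m$ terms. In each of them
$D(\la_f)\geqslant N^{-m}D(\la)$ by \eqref{neigh}. It remains to note that the
areas add up to $-2\pi\chi(S)$ and that $\chi(S)\leqslant-1$.
\end{proof}

The heat kernel has the expansion $p_t=\sum_\la e^{-tc_\la}D(\la)\chi_\la$, where
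$c_\la\geqslant0$ is the Casimir eigenvalue. By the formulas of Frobenius and
Frobenius--Schur, the number $D(\la)\int\chi_\la(R)$ has modulus at most
$D(\la)^{\chi(S)}$. Lemma~\ref{lem:tail} and dominated convergence show that for
large $N$ the constants $Z_{N,t}$ in \eqref{measure} have a limit $Z_N$ as
$t\to0$, and
\begin{equation}\label{zn}
Z_N=1+O(N^{-1/4}).
\end{equation}
We always take $N$ so large that $1/2\leqslant Z_N\leqslant2$. Since $p_t$ tends
to zero uniformly away from the identity, every limit point of $\mu_t$ is
supported on $\Hom(\Ga,\G_N)$. Corollary~\ref{cor:crude} allows us to pass to the
limit termwise in $\int\tr w\,d\mu_t$, which gives
\begin{equation}\label{wilson}
Z_N\,\EE\tr\rho_N(w)=\sum_\la D(\la)\,I_\la(w).
\end{equation}

\subsection{Dependence on $N$}\label{subsec:dep}

Introduce the normalized truncations of \eqref{wilson},
\[
J_K(w;N)=\frac1N\sum_{|\la|<K}D(\la)\,I_\la(w).
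\]
If $w$ has length at most $L$ and $N\geqslant CK^2$, then Lemma~\ref{lem:tail}
and Corollary~\ref{cor:crude} give
\begin{equation}\label{trunc}
\Big|\frac{Z_N}{N}\,\EE\tr\rho_N(w)-J_K(w;N)\Big|\leqslant N^{CL^2-K/4}.
\end{equation}

We call the series $\SO$ and $\Sp$ {\it dual} to each other, and the series $\SU$
dual to itself. A star will mark the objects associated with the dual series. For
$\SO$ and $\Sp$ this duality reflects the two specializations $\pm N$ of the
parameter of the Brauer algebra.

\begin{lem}\label{lem:rat}
Let $w$ have length at most $L$ and set $M=2rK+L$. For $N\geqslant CM$ the number
$J_K(w;N)$ is the value of a rational function in $N$ whose denominator divides
\begin{equation}\label{denom}
N\prod_{j=-M}^{M}(N+j)^M.
\end{equation}
These rational functions satisfy $J_K^*(w;N)=J_K(w;-N)$.
\end{lem}

\begin{proof}
We use two known facts. The first concerns the universal characters of Koike and
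Terada \cite{kt,k}. For $N\geqslant CK$ the labels of size less than $K$ are
parameterized by partitions, or by pairs of partitions in the case of $\SU_N$.
The character $\chi_\la(g)$ is a polynomial in the traces $p_j=\tr g^j$, $j\ne0$,
with coefficients independent of $N$. Its monomials $p_{j_1}\dots p_{j_s}$
satisfy $\sum|j_i|\leqslant|\la|$. The substitution $p_j\mapsto-p_j$ takes
$\chi_\la$ to $(-1)^{|\la|}\chi^*_{\la'}$, where the prime denotes conjugation of
partitions. Setting $g=1$ shows that $D(\la)$ is a polynomial in $N$ and that
\[
D^*(\la';N)=(-1)^{|\la|}D(\la;-N).
\]
For $\SO$ and $\Sp$ these polynomials are given by the hook formulas of
\cite[Sec.~3.2]{mr}.

The second fact concerns the integrals
\[
T(N)=\int\tr w_1\dots\tr w_s
\]
for words of total length at most $M$. For $N>M$ the integrals over $\SU_N$ and
$\SO_N$ coincide with those over $\U_N$ and $\Or_N$. By the Weingarten formula
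\cite{cs,cmat}, they are polynomial combinations of products of Weingarten
functions, one for each generator. For a generator occurring $2a$ times, this
function is a linear combination with constant coefficients of the reciprocals of
\[
\prod_{(i,j)\in\nu}(N+j-i)\qquad\text{or}\qquad
\prod_{(i,j)\in\nu}(N+2j-i-1),\qquad \nu\vdash a,
\]
in the unitary and orthogonal case, respectively. So for $N\geqslant CM$ the
function $T(N)$ is rational, with denominator dividing
$\prod_{|j|\leqslant M}(N+j)^M$. Moreover,
\[
T^*(N)=(-1)^s\,T(-N);
\]
see \cite{mp1} for the unitary case and \cite{mp2} for the orthogonal and
symplectic cases. This also gives the denominator in the symplectic case.

Since $R$ has length $2r$, each $I_\la(w)$ with $|\la|<K$ is a linear combination
of such integrals with constant coefficients. This proves the first claim. One of
the traces in each integral is $\tr w$ and the others come from $\chi_\la(R)$,
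so that
\[
I^*_{\la'}(w;N)=-(-1)^{|\la|}I_\la(w;-N).
\]
Multiplying by $D^*(\la';N)/N$ and summing over $\la$ gives the second claim.
\end{proof}

\begin{prop}\label{prop:weak}
For each $\ga\in\Ga$ with $\ga\ne1$ we have $\EE\tr\rho_N(\ga)=O(1)$ as
$N\to\infty$. For $\G_N=\SU_N$ we have $\EE\tr\rho_N(\ga)=O(N^{-1})$.
\end{prop}

\begin{proof}
Take the closed geodesic in the free homotopy class of $\ga$, traversed several
times if $\ga$ is a proper power. Subdivide it into short segments and move their
endpoints slightly into general position. This gives a polygon $c$ with
$\kappa(c)\leqslant\pi$. Let $m$ be the number of its regions and let $w\in F$ be
a word it represents. The image of $w$ in $\Ga$ is conjugate to $\ga$.

Fix $K$ so large that the right hand side of \eqref{trunc} is at most $N^{-2}$.
For $|\la|<K$, all labels occurring in \eqref{key} have size less than $K+m$ by
\eqref{neigh}. So the number of terms is bounded independently of $N$, and
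\eqref{key} gives $J_K(w;N)=O(N^{-1/2})$. Being rational, this function is
$O(N^{-1})$. For $\SU_N$ it is also even, and hence $O(N^{-2})$. Now apply
\eqref{zn} and \eqref{trunc}.
\end{proof}

\begin{example}
Let $S$ be orientable of genus two and let $\ga=[a_1,b_1]$. The corresponding
geodesic is simple, and its two regions have area $2\pi$ each. Integrating first
over $a_2$ and $b_2$, we find
\[
Z_N\,\EE\tr\rho_N(\ga)=\sum_{L(\mu)\subset L(\la)\ot V}\frac1{D(\la)\,D(\mu)}.
\]
Thus the exponents in \eqref{key} cannot be improved in general. The two terms
with a trivial label contribute $2/N$, so the order $N^{-1}$ in
Proposition~\ref{prop:weak} is attained.
\end{example}

\section{Spectra of random representations}\label{sec:spec}

Let $x\in\Mat_k\ot\CC[\Ga]$ be self-adjoint. Write it as the image of a
self-adjoint element
\begin{equation}\label{lift}
\widetilde x=\sum_w A_w\ot w\in\Mat_k\ot\CC[F],\qquad
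\sum_w\|A_w\|\leqslant B,
\end{equation}
in which all words have length at most $L$. The norm and spectrum of $x$ are
taken in $\Mat_k\ot C^*_r(\Ga)$. The spectra of $x$ and $\rho_N(x)$ lie in
$[-B,B]$. In this section the constants $C$ depend only on $S$, $L$ and $B$.

\subsection{Main theorem}\label{subsec:mt}

For a continuous real function $h$ on $[-B,B]$ let $\|h\|$ be its supremum norm,
and set
\[
\Psi_N(h)=\frac{Z_N}{kN}\,\EE\tr h\big(\rho_N(x)\big),\qquad
\nu_0(h)=\Big(\frac1k\tr\ot\,\tau\Big)\big(h(x)\big).
\]
We have $|\Psi_N(h)|\leqslant2\|h\|$. For polynomials $h$,
Proposition~\ref{prop:weak} and \eqref{zn} give $\Psi_N(h)\to\nu_0(h)$.

Suppose that $h$ is a polynomial of degree at most $q$, where $q\geqslant1$. Its
coefficients in the Chebyshev basis $T_j(u/B)$ are at most $2\|h\|$ in modulus,
and the moduli of the coefficients of $T_j$ add up to at most $3^j$. Hence
\[
h(\widetilde x)=\sum_w H_w\ot w,\qquad \sum_w\|H_w\|\leqslant3^{q+1}\|h\|,
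\]
where the words have length at most $qL$. Take $K=C_1q^2$ with a large integer
constant $C_1$, the same for all three series, and put
\[
\Phi(t)=\sum_w\frac{\tr H_w}{k}\,J_K(w;1/t).
\]
By \eqref{trunc} and Lemma~\ref{lem:rat}, $\Phi$ is a rational function such that
\begin{equation}\label{approx}
\big|\Psi_N(h)-\Phi(1/N)\big|\leqslant\|h\|\,N^{-2}
\qquad\text{for}\quad N\geqslant Cq^4.
\end{equation}
In particular, $\Phi$ is regular at $t=0$. Set $M=2rK+qL$, so that
$M\leqslant Cq^2$, and let $d=1+M(2M+1)$ be the degree of \eqref{denom}. Then
\[
\Phi(t)=\frac{P(t)}{Q(t)},\qquad Q(t)=\prod_{j=1}^M(1-j^2t^2)^M,
\]
where $P$ is a polynomial of degree at most $d\leqslant Cq^4$.

Choose an even integer $N_1$ with $4d^2\leqslant N_1\leqslant Cq^8$ such that
\eqref{approx} holds for $N\geqslant N_1$. On the interval $I=[0,1/N_1]$ we have
\begin{equation}\label{qbound}
0\leqslant1-Q(t)\leqslant M^4t^2\leqslant1/4.
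\end{equation}
So $|P(1/N)|\leqslant3\|h\|$ for all even $N\geqslant N_1$. Every point of $I$ is
within $N_1^{-2}$ of one of these points $1/N$. Markov's inequality
\[
\sup_I|P'|\leqslant2d^2N_1\,\sup_I|P|
\]
therefore gives $\sup_I|P|\leqslant3\|h\|+\frac12\sup_I|P|$. Applying Markov's
inequality twice more, we obtain
\begin{equation}\label{markov}
\sup_I|P|\leqslant6\|h\|,\qquad \sup_I|P'|\leqslant Cq^{16}\|h\|,\qquad
\sup_I|P''|\leqslant Cq^{32}\|h\|.
\end{equation}

Note that $P(0)=\Phi(0)=\nu_0(h)$, and set $\nu_1(h)=P'(0)=\Phi'(0)$. By
\eqref{approx}, $\nu_1(h)$ is the limit of $N(\Psi_N(h)-\nu_0(h))$. So it does not
depend on $q$ and is linear in $h$. Taylor's formula together with
\eqref{approx}--\eqref{markov} yields
\begin{equation}\label{master}
\Big|\Psi_N(h)-\nu_0(h)-\frac{\nu_1(h)}N\Big|\leqslant
\frac{Cq^{32}}{N^2}\,\|h\|
\end{equation}
for $N\geqslant N_1$. For $N<N_1$ the left hand side is at most
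$C(1+q^{16}/N)\|h\|$, and \eqref{master} holds as well because $N_1\leqslant Cq^8$.
Finally, Lemma~\ref{lem:rat} gives $\Phi^*(t)=\Phi(-t)$, so that
\begin{equation}\label{dual}
\nu_1^*(h)=-\nu_1(h).
\end{equation}

Now let $h$ be smooth, with the Chebyshev expansion $h(u)=\sum_j h_jT_j(u/B)$.
Parseval's identity for the function $h(B\cos\theta)$ and the Cauchy--Schwarz
inequality give
\[
\sum_{j\geqslant0}(1+j)^{32}\,|h_j|\leqslant C\,\|h\|_{C^{33}}.
\]
By \eqref{markov}, we can define $\nu_1(h)$ by termwise summation. Then
\eqref{dual} remains valid, and \eqref{master} becomes
\begin{equation}\label{smooth}
\Big|\Psi_N(h)-\nu_0(h)-\frac{\nu_1(h)}N\Big|\leqslant
\frac{C}{N^2}\,\|h\|_{C^{33}}.
\end{equation}

Suppose that $h\geqslant0$ and that $h$ vanishes on $\spec x$. Then $\nu_0(h)=0$,
and \eqref{smooth} shows that $\nu_1(h)=\lim N\Psi_N(h)\geqslant0$. The same
argument for the dual series gives $\nu_1^*(h)\geqslant0$. Hence $\nu_1(h)=0$ by
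\eqref{dual}, and
\begin{equation}\label{count}
\EE\tr h\big(\rho_N(x)\big)\leqslant\frac{Ck}{N}\,\|h\|_{C^{33}}.
\end{equation}
Given $0<\ve\leqslant1$, mollify the indicator function of the set of points at
distance at least $\ve/2$ from $\spec x$. This produces a function $h\geqslant0$
which vanishes on $\spec x$, equals $1$ at distance at least $\ve$ from it, and
satisfies $\|h\|_{C^{33}}\leqslant C\ve^{-33}$. For this $h$, the left hand side
of \eqref{count} bounds the expected number of eigenvalues of $\rho_N(x)$ outside
$\spec x+(-\ve,\ve)$. This proves \eqref{mainf}.

Applying \eqref{mainf} to $y^*y$, we find that for any $y\in\Mat_k\ot\CC[\Ga]$
and $\ve>0$ the inequality $\|\rho_N(y)\|\leqslant\|y\|+\ve$ holds with
probability tending to one. The opposite inequality follows by a known argument
with simplicity; cf. \cite{ms}. Suppose that $\|\rho_N(y)\|\leqslant\|y\|-\ve$
with probability bounded away from zero along a subsequence. Enumerate the
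elements $y_1,y_2,\dots$ of $\Mat_k\ot\CC[\Ga]$ with coefficients in
$\mathbb Q(i)$. We can then choose deterministic representations $\pi_j$ with
\[
\|\pi_j(y)\|\leqslant\|y\|-\ve,\qquad
\|\pi_j(y_l)\|\leqslant\|y_l\|+1/j\quad\text{for}\quad l\leqslant j.
\]
The function $z\mapsto\limsup_j\|\pi_j(z)\|$ is a nonzero $C^*$-seminorm dominated
by the reduced norm. Since $\Ga$ is torsion-free, hyperbolic and nonelementary,
the algebra $\Mat_k\ot C^*_r(\Ga)$ is simple \cite{h}. So this seminorm is the
reduced norm, which contradicts the choice of $\pi_j$. We have proved the
following theorem.

\begin{thm}\label{thm:main}
Let $\Ga$ be the fundamental group of a closed hyperbolic surface $S$, orientable
or not. Let $\rho_N$ be its random representation in $\SU_N$, $\SO_N$ or $\Sp_N$
defined by \eqref{measure}. Then for every $y\in\Mat_k\ot\CC[\Ga]$,
\[
\|\rho_N(y)\|\to\|y\|\qquad\text{in probability as}\quad N\to\infty.
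\]
Moreover, if $x$ is self-adjoint and has a presentation \eqref{lift} with words
of length at most $L$, then for $0<\ve\leqslant1$
\[
\PP\big\{\spec\rho_N(x)\not\subset\spec x+(-\ve,\ve)\big\}
\leqslant\frac{C\,k}{\ve^{33}N},
\]
where $C$ depends only on $S$, $L$ and $B$.\qed
\end{thm}

\subsection{Unitary groups and flat bundles}\label{subsec:fb}

We give two applications. For the first, let $\rho_N$ be the random
representation in $\SU_N$, and let $\theta$ be an independent Haar element of the
compact group $\Hom(\Ga,\U_1)$. The product $\theta\rho_N$ is a random
representation in $\U_N$. For orientable $S$, every representation in $\U_N$ is
such a product.

The map $\ga\mapsto\theta(\ga)\ga$ extends to an automorphism of $C^*_r(\Ga)$ and
preserves the parameters $L$ and $B$ of \eqref{lift}. Conditioning on $\theta$
therefore gives the following.

\begin{cor}\label{cor:un}
Both statements of Theorem~\ref{thm:main} hold for the random representations
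$\theta\rho_N$ of $\Ga$ in $\U_N$.\qed
\end{cor}

For the second application, recall that a unitary representation $\rho$ of $\Ga$
defines a flat Hermitian bundle over $S$. Let $\Delta_\rho$ be its Laplacian. The
bottom of the spectrum of the Laplacian on the hyperbolic plane $\mathbb H^2$ is
$1/4$. Hide and Magee \cite{hm} showed how strong convergence transfers this
bound to covering surfaces. Zargar \cite{z} applied their method to random flat
bundles over surfaces with cusps, where the fundamental group is free. We now get
the corresponding result for closed surfaces.

\begin{cor}\label{cor:gap}
For each of the groups $\U_N$, $\SU_N$, $\SO_N$ and $\Sp_N$, the smallest
eigenvalue of the Laplacian of the random flat bundle over $S$ converges in
probability to $1/4$ as $N\to\infty$.
\end{cor}

\begin{proof}
Let $\mathcal D\subset\mathbb H^2$ be a bounded fundamental domain and let
$H(u,v)$ be the heat kernel of $\mathbb H^2$ at time one. Denote by $a_\ga$ the
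operator in $L^2(\mathcal D)$ with the kernel $H(u,\ga v)$. For every unitary
representation $\rho$, restriction of sections to $\mathcal D$ identifies
\[
e^{-\Delta_\rho}=\sum_{\ga\in\Ga}a_\ga\ot\rho(\ga).
\]
For the regular representation this is the heat operator of $\mathbb H^2$, whose
norm is $e^{-1/4}$.

The operators $a_\ga$ are compact, and $\sum\|a_\ga\|<\infty$ by the Gaussian
decay of $H$. Given $\ve>0$, we may therefore keep finitely many terms and
compress them to a common finite-dimensional subspace of $L^2(\mathcal D)$,
changing the sum by at most $\ve$ in norm for all $\rho$ at once. The result is
the image of a fixed element of $\Mat_k\ot\CC[\Ga]$. By Theorem~\ref{thm:main} and
Corollary~\ref{cor:un}, the norm of the random heat operator tends to $e^{-1/4}$
in probability, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab}
M. F. Atiyah and R. Bott, {\it The Yang--Mills equations over Riemann surfaces},
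Philos. Trans. Roy. Soc. London Ser. A {\bf 308} (1983).

\bibitem{cgtv}
C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel,
{\it A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{cgv}
C.-F. Chen, J. Garza-Vargas and R. van Handel,
{\it A new approach to strong convergence II. The classical ensembles},
arXiv:2412.00593.

\bibitem{cm}
B. Collins and C. Male, {\it The strong asymptotic freeness of Haar and
deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014).

\bibitem{cmat}
B. Collins and S. Matsumoto, {\it On some properties of orthogonal Weingarten
functions}, J. Math. Phys. {\bf 50} (2009).

\bibitem{cs}
B. Collins and P. \'Sniady, {\it Integration with respect to the Haar measure on
unitary, orthogonal and symplectic group}, Comm. Math. Phys. {\bf 264} (2006).

\bibitem{d}
A. Dahlqvist, {\it Large $N$ limit of Wilson loops on orientable closed surfaces
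in the light of Koike--Schur--Weyl duality and spin networks}, arXiv:2603.11374.

\bibitem{g}
W. M. Goldman, {\it The symplectic nature of fundamental groups of surfaces},
Adv. Math. {\bf 54} (1984).

\bibitem{glm}
R. Guralnick, M. Larsen and C. Manack, {\it Low degree representations of simple
Lie groups}, Proc. Amer. Math. Soc. {\bf 140} (2012).

\bibitem{ht}
U. Haagerup and S. Thorbj{\o}rnsen, {\it A new application of random matrices:
${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. {\bf 162} (2005).

\bibitem{h}
P. de la Harpe, {\it On simplicity of reduced $C^*$-algebras of groups},
Bull. Lond. Math. Soc. {\bf 39} (2007).

\bibitem{hm}
W. Hide and M. Magee, {\it Near optimal spectral gaps for hyperbolic surfaces},
Ann. of Math. {\bf 198} (2023).

\bibitem{k}
K. Koike, {\it On the decomposition of tensor products of the representations of
the classical groups: by means of the universal characters},
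Adv. Math. {\bf 74} (1989).

\bibitem{kt}
K. Koike and I. Terada, {\it Young-diagrammatic methods for the representation
theory of the classical groups of type $B_n$, $C_n$, $D_n$},
J. Algebra {\bf 107} (1987).

\bibitem{lm}
L. Louder and M. Magee, {\it Strongly convergent unitary representations of limit
groups}, with an appendix by W. Hide and M. Magee,
J. Funct. Anal. {\bf 288} (2025).

\bibitem{m1}
M. Magee, {\it Random unitary representations of surface groups I: asymptotic
expansions}, Comm. Math. Phys. {\bf 391} (2022).

\bibitem{m2}
M. Magee, {\it Random unitary representations of surface groups II: the large $n$
limit}, Geom. Topol. {\bf 29} (2025).

\bibitem{m3}
M. Magee, {\it Strong convergence of unitary and permutation representations of
groups}, arXiv:2503.21619.

\bibitem{mp1}
M. Magee and D. Puder, {\it Matrix group integrals, surfaces, and mapping class
groups I: $U(n)$}, Invent. Math. {\bf 218} (2019).

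\bibitem{mp2}
M. Magee and D. Puder, {\it Matrix group integrals, surfaces, and mapping class
groups II: $O(n)$ and $Sp(n)$}, Math. Ann. {\bf 388} (2024).

\bibitem{mpv}
M. Magee, D. Puder and R. van Handel, {\it Strong convergence of uniformly random
permutation representations of surface groups}, arXiv:2504.08988.

\bibitem{ms}
M. Magee and M. de la Salle, {\it Strong asymptotic freeness of Haar unitaries in
quasi-exponential dimensional representations}, arXiv:2409.03626.

\bibitem{mr}
A. I. Molev and N. Rozhkovskaya, {\it Characteristic maps for the Brauer
algebra}, arXiv:1112.0620.

\bibitem{s}
A. N. Sengupta, {\it The volume measure for flat connections as limit of the
Yang--Mills measure}, J. Geom. Phys. {\bf 47} (2003).

\bibitem{v}
D. Voiculescu, {\it Limit laws for random matrices and free products},
Invent. Math. {\bf 104} (1991).

\bibitem{w}
E. Witten, {\it On quantum gauge theories in two dimensions},
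Comm. Math. Phys. {\bf 141} (1991).

\bibitem{z}
M. Zargar, {\it Random flat bundles and equidistribution}, arXiv:2210.09547.

\end{thebibliography}

\end{document}
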